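# Blow-up for the Zakharov system without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every negative-energy solution of the three-dimensional Zakharov system blows up in finite or infinite time, with no symmetry or decay assumption. The same holds in the whole blow-up region below the ground state. This removes the radial hypothesis from the blow-up alternatives of Merle and of Guo, Nakanishi and Wang. In two dimensions we give a finite-time blow-up criterion for non-radial data near the critical mass. For radial data in dimensions three and four, we prove finite-time blow-up throughout the blow-up region below the ground state.

## 1. Introduction

We consider the Zakharov system on $\mathbb R^d$, $d=2,3,4$, with the sound speed scaled to one:

$$
iu_t+\Delta u=nu,\qquad n_t+\operatorname{div}v=0,\qquad v_t+\nabla(n+|u|^2)=0,\qquad \operatorname{curl}v=0. \tag{1}
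$$

A *solution* is a maximal solution in $C((T_-,T_+);H^1\times L^2\times L^2)$ given by the local theory: [BC, GTV] for $d\le3$, and [CHN] for $d=4$. Solutions depend continuously on their data and retain higher regularity. Writing $\|\cdot\|$ for the $L^2$ norm, they conserve the mass $M=\|u\|^2$ and the energy

$$
H=\int e\,dx,\qquad e=|\nabla u|^2+n|u|^2+\tfrac12n^2+\tfrac12|v|^2 .
$$

For $d\le3$, $\|\nabla u(t)\|\to\infty$ at any finite endpoint of the lifespan.

For $d=2,3$, let $Q$ be the positive radial decaying solution of $-\Delta Q+Q=Q^3$, and put $m=\|Q\|^2$. For $d=4$, let $W=(1+|x|^2/8)^{-1}$. The *blow-up region below the ground state* is

$$
MH<m^2,\qquad M\|\nabla u_0\|^2>3m^2\qquad(d=3), \tag{2}
$$

$$
H<\tfrac12\|\nabla W\|^2,\qquad \|\nabla u_0\|>\|\nabla W\|\qquad(d=4). \tag{3}
$$

Both regions contain all data with $H<0$. Region (2) is the one in [GNW, Theorem 1.1(b)].

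### Previous results

Merle [M] proved that radial negative-energy solutions in $d=2,3$ blow up in finite or infinite time. Guo, Nakanishi and Wang [GNW] extended this alternative to radial data in (2), and Guo and Nakanishi [GN] to radial data in (3). Recently Liu [L] proved that radial negative-energy solutions in $d=2,3$ blow up in finite time.

Particular blow-up solutions were constructed in [GM] for $d=2$, in [Yi] for $d=3$, and in [KS] for $d=4$. Ghoul, Liu and Masmoudi [GLM] proved that the small-parameter solutions of [GM] are stable under non-radial perturbations.

All the general criteria above require radial symmetry. The extension of Merle's theorem to non-radial solutions is stated as an open question in [CCS, Remark 2.2]. Blow-up in region (3) is listed as a remaining question in [CN].

For the 3D cubic NLS, the non-radial alternative is due to Holmer and Roudenko [HR], and finite-time blow-up to Yang [Ya]. Those proofs use Galilean invariance, or the fact that the momentum density is the mass flux. Both properties fail for (1).

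### New results

Our main theorem answers the non-radial question in three dimensions.

**Theorem 1.** *Let $d=3$, $M>0$, $H_0<m^2/M$ and $\Lambda>0$. There is $T_0=T_0(M,H_0,\Lambda)$ with the following property. If a solution has mass $M$ and energy $H\le H_0$, and satisfies (2), then*

$$
\frac1{|J|}\int_J\|\nabla u(t)\|^3\,dt\ge\Lambda
$$

*for every compact interval $J$ in its lifespan with $|J|\ge T_0$.*

*In particular, for every solution satisfying (2), and hence for every negative-energy solution, either $T_+<\infty$ or*

$$
\lim_{T\to\infty}\frac1T\int_0^T\|\nabla u(t)\|^3\,dt=\infty .
$$

*The same holds for negative times.*

The threshold is sharp, since the standing wave $(e^{it}Q,-Q^2,0)$ gives equality in both conditions of (2).

In two dimensions we obtain finite-time blow-up without symmetry.

**Theorem 2.** *Let $d=2$. There are absolute constants $\alpha_*,C_*>0$ such that every solution with $H<0$ and $M<m+\alpha_*$ has the following properties.*

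*(a) If $H<-C_*(M-m)$, then both $T_-$ and $T_+$ are finite.*

*(b) Infinite-time blow-up does not occur: if $T_+=\infty$, the solution is bounded in $H^1\times L^2\times L^2$ on $[0,\infty)$.*

The hypotheses of (a) define an open set in the energy space. It contains $u_0=(1+\varepsilon)\lambda Q(\lambda x)$, $n_0=-|u_0|^2$, $v_0=0$ for all $\lambda^2>C_*$ and all small $\varepsilon>0$.

Finally, we extend Liu's theorem to positive energies and to dimension four.

**Theorem 3.** *Let $d=3$ or $4$. Every radial solution satisfying (2) or (3), respectively, has finite lifespan in both time directions.*

We do not prove that the blow-up in Theorem 1 occurs in finite time. We also do not exclude the bounded alternative in Theorem 2(b) when the inequality in (a) fails.

### Method

We start from the idea of [GNW]: the rate of change of the virial is the derivative of the Hamiltonian along a dilation, and the variational characterization of $Q$ determines its sign. Without symmetry, a solution may split into pieces moving at unknown, possibly supersonic, velocities. A virial centred on one piece then acquires a term of unknown sign.

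We avoid following the pieces. We rescale space and time by the length of the time interval and pass to a limit measure. Where the nonlinearity survives, the limiting stress tensor has rank at most one. The virial of a dilation in two suitable directions therefore vanishes there. An anisotropic variational estimate, in which the directions may vary from point to point, shows that this is impossible under (2).

Virial identities orthogonal to the conserved momentum have been used in scattering problems, for example in [P]. The relation between rank and dimension for divergence-free measures is known [ADHR, A], and we prove the case we need. Theorems 2 and 3 use Liu's device of shrinking the localization radius. We combine it with a moving centre in Theorem 2, and with the wave correction to the virial from [GNW] in Theorem 3.

## 2. Local conservation laws

Set $X(t)=\|\nabla u(t)\|^2$ and

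$$
\rho=|u|^2,\quad j=\operatorname{Im}(\bar u\nabla u),\quad p=j+nv,\quad K(u)=\operatorname{Re}(\nabla u\otimes\nabla\bar u),\quad L=v\otimes v .
$$

Define the stress tensor

$$
S=2K+L+\big(n\rho+\tfrac12n^2-\tfrac12|v|^2\big)I=2K+L+(e-\operatorname{tr}K-\operatorname{tr}L)I. \tag{4}
$$

For smooth solutions, (1) gives

$$
j_t+2\operatorname{div}K-\tfrac12\nabla\Delta\rho=-\rho\nabla n,\qquad
(nv)_t+\operatorname{div}L+\tfrac12\nabla(n^2-|v|^2)=-n\nabla\rho .
$$

Adding these, we obtain the local laws that underlie Merle's virial identity:

$$
\rho_t+2\operatorname{div}j=0,\qquad p_t+\operatorname{div}S=\tfrac12\nabla\Delta\rho. \tag{5}
$$

All these densities are continuous maps from the energy space to $L^1$. By approximation, (5) holds for every solution, and it may be tested against smooth bounded functions with bounded derivatives. In particular $P=\int p$ is conserved.

We also record

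$$
e=|\nabla u|^2-\tfrac12|u|^4+\tfrac12(n+\rho)^2+\tfrac12|v|^2, \tag{6}
$$

$$
\int\operatorname{tr}S=dH-(d-2)X-(d-1)\|v\|^2. \tag{7}
$$

For symmetric matrices we write $A:B=\operatorname{tr}(AB)$.

## 3. Proof of Theorem 1

In this section $d=3$ and $h=m^2/M$, so $H_0<h$. Constants may depend on $M$ and $H_0$.

The sharp Gagliardo–Nirenberg inequality [W], with $\|\nabla Q\|^2=3m$ and $\|Q\|_4^4=4m$, gives

$$
\tfrac12\|f\|_4^4\le2h^{-1/2}\big(\|\nabla f\|^2/3\big)^{3/2}\qquad\text{if }\|f\|^2\le M. \tag{8}
$$

By (6) and (8), $X(t)=3h$ would imply $H\ge h$. By continuity, (2) therefore gives

$$
X(t)>3h\quad\text{throughout the lifespan.} \tag{9}
$$

The same inequalities show that $H<0$ forces $X>27h/4$, so negative energy implies (2). Combining (6), (8) and (9), we also get

$$
M+X+\|u\|_4^4+\|n\|^2+\|v\|^2\le CX^{3/2}. \tag{10}
$$

### 3.1. A directional variational estimate

Let $\mathcal G$ be the compact convex set of real symmetric nonnegative $3\times3$ matrices of trace one. The next lemma strengthens (9): the kinetic energy in any slowly varying direction is almost at least $h$.

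**Lemma 4.** *For every $\delta>0$ there is $\kappa>0$ with the following property. Let $f\in H^1$ satisfy*

$$
\|f\|^2=M,\qquad X:=\|\nabla f\|^2\ge3h,\qquad X-\tfrac12\|f\|_4^4\le H_0 .
$$

*If $G:\mathbb R^3\to\mathcal G$ has Lipschitz constant at most $\kappa$, then*

$$
A:=\int G:K(f)\,dx\ge h-\delta X^{3/2}.
$$

*Proof.* **Constant $G$.** Let $\|g\|^2\le M$. Choose any orthonormal coordinates, apply (8) after a volume-preserving diagonal change of variables, and optimize. This gives

$$
\tfrac12\|g\|_4^4\le2h^{-1/2}\|\partial_1g\|\|\partial_2g\|\|\partial_3g\|
\le h^{-1/2}\|\partial_ig\|\big(\|\nabla g\|^2-\|\partial_ig\|^2\big)
$$

for each $i$. Take coordinates that diagonalize $G$, and average over $i$ with the eigenvalues of $G$ as weights. The function $s\mapsto\sqrt s\,(\|\nabla g\|^2-s)$ is concave, so

$$
\tfrac12\|g\|_4^4\le h^{-1/2}\Big(\int G:K(g)\Big)^{1/2}\int(I-G):K(g). \tag{11}
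$$

**Localization.** Let $0<\varepsilon<1$. By dilating a smooth approximation of the indicator of a ball, choose $\chi\in C_c^\infty$ with $0\le\chi\le1$ and

$$
\int\chi^4\ge(1-\varepsilon)\int\chi^2,\qquad \int|\nabla\chi|^2\le\varepsilon\int\chi^2,\qquad\|\nabla\chi\|_\infty^2\le\varepsilon .
$$

Take $\kappa$ so small that $|G(x)-G(y)|\le\varepsilon$ in operator norm whenever $x-y\in\operatorname{supp}\chi$. Put $f_y=\chi(\cdot-y)f$, $d\nu=dy/\int\chi^2$, and

$$
A_y=\int G(y):K(f_y)\,dx,\qquad B_y=\int(I-G(y)):K(f_y)\,dx\ge0 .
$$

By the triangle inequality and $X\ge3h$,

$$
\sqrt{A_y}\le\sqrt{A+\varepsilon X}+\sqrt{\varepsilon M}\le\sqrt A+C\sqrt{\varepsilon X}.
$$

Since $\int\chi\nabla\chi=0$, we have $\int K(f_y)\,d\nu(y)=K(f)+|f|^2\Gamma$, where $\Gamma\ge0$ is a constant matrix of trace at most $\varepsilon$. Hence

$$
\int B_y\,d\nu\le X-A+C\varepsilon X .
$$

Also $\int\|f_y\|_4^4\,d\nu\ge(1-\varepsilon)\|f\|_4^4$. Apply (11) to $f_y$ and $G(y)$, and integrate in $y$. Using $0\le A\le X$ and (8), we get

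$$
\tfrac12\|f\|_4^4\le\sqrt{A/h}\,(X-A)+C\sqrt\varepsilon\,X^{3/2}. \tag{12}
$$

**Conclusion.** If $A\ge h$ there is nothing to prove. Otherwise let $s=\sqrt{A/h}<1$. By (12) and $X\ge3h$,

$$
H_0+C\sqrt\varepsilon X^{3/2}\ge A+(1-s)(X-A)\ge h\big(1+(1-s)^2(2+s)\big)\ge h .
$$

Choose $\varepsilon$ so that $C\sqrt\varepsilon\,h\le\delta(h-H_0)$. Then $\delta X^{3/2}\ge h$, and the assertion follows from $A\ge0$. ∎

### 3.2. Rank and dimension

**Lemma 5.** *Let $\mu$ be a positive Radon measure on an open subset of $\mathbb R^N$. Let $F$ be a bounded Borel matrix field with $N$ columns such that $\int F\nabla\varphi\,d\mu=0$ for all $\varphi\in C_c^\infty$. If $z_0$ is a $\mu$-Lebesgue point of $F$ and $\operatorname{rank}F(z_0)\ge2$, then $\mu(B_r(z_0))=O(r^{3/2})$ as $r\to0$.*

*Proof.* Take $z_0=0$. Choose orthonormal vectors $b_1,b_2$ in the row space of $F(0)$. Constant linear combinations of the rows of $F$ give bounded vector fields $f_1,f_2$ with $\operatorname{div}(f_i\mu)=0$ and $f_i(0)=b_i$.

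Let $E=|f_1-b_1|+|f_2-b_2|$. Fix $r_0$ such that $\overline{B_{2r_0}}$ lies in the domain and

$$
\int_{B_r}E\,d\mu\le\tfrac1{10}\mu(B_r)\qquad(0<r\le r_0). \tag{13}
$$

For $0<\tau<r_0$, put $k_\tau=(|z|^2+\tau^2)^{-3/4}$ and $\varphi_i=(b_i\cdot z)k_\tau$. Then $|\nabla\varphi_i|\le\frac52k_\tau$, and

$$
\sum_{i=1}^2b_i\cdot\nabla\varphi_i=k_\tau\Big(2-\frac32\,\frac{(b_1\cdot z)^2+(b_2\cdot z)^2}{|z|^2+\tau^2}\Big)\ge\tfrac12k_\tau .
$$

Test $\operatorname{div}(f_i\mu)=0$ with $\zeta\varphi_i$, where $\zeta\in C_c^\infty(B_{2r_0})$ equals one on $B_{r_0}$, and sum over $i$. The contribution from outside $B_{r_0}$ is bounded uniformly in $\tau$. Thus

$$
\int_{B_{r_0}}\big(\tfrac12-\tfrac52E\big)k_\tau\,d\mu\le C .
$$

The superlevel sets of $k_\tau$ are balls centred at $0$. So (13) and the layer-cake formula give $\int_{B_{r_0}}Ek_\tau\,d\mu\le\frac1{10}\int_{B_{r_0}}k_\tau\,d\mu$. Therefore $\int_{B_{r_0}}k_\tau\,d\mu\le4C$. Since $k_\tau\ge(2\tau^2)^{-3/4}$ on $B_\tau$, the lemma follows. ∎

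### 3.3. The rescaled limit

Suppose Theorem 1 fails. After time translations, there are solutions $(u_k,n_k,v_k)$ on $[0,T_k]$ with $T_k\to\infty$, which have mass $M$ and energy at most $H_0$, and satisfy (9) and

$$
\frac1{T_k}\int_0^{T_k}X_k(t)^{3/2}\,dt\le\Lambda. \tag{14}
$$

**Step 1: limit measures.** Let $\Omega=(0,1)\times\mathbb T^3$, where $\mathbb T^3=\mathbb R^3/\mathbb Z^3$. For $f\in L^1((0,T_k)\times\mathbb R^3)$, define a measure $[f]_k$ on $\Omega$ by

$$
\int_\Omega\varphi\,d[f]_k=\frac1{T_k}\int_0^{T_k}\!\!\int_{\mathbb R^3}\varphi\Big(\frac t{T_k},\frac x{T_k}\Big)f(t,x)\,dx\,dt .
$$

Here $\varphi$ is regarded as periodic in $x$. Projecting to the torus prevents any loss at spatial infinity. Set

$$
g_k=\big(1+\|u_k(t)\|_{H^1}\big)\big(|u_k|^2+|\nabla u_k|^2\big)+|u_k|^4+n_k^2+|v_k|^2 .
$$

By (10) and (14), the measures $[g_k]_k$ have bounded mass. Along a subsequence they converge, against $C_c(\Omega)$, to a finite positive measure $\mu$.

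The densities $p,S,e,K,L,|u|^4$ of the $k$-th solution are pointwise bounded by $Cg_k$. Along a further subsequence, their measures converge to

$$
\bar p\,\mu,\quad\bar S\mu,\quad\bar e\,\mu,\quad\bar K\mu,\quad\bar L\mu,\quad\bar\sigma\mu,
$$

with bounded Borel densities. Linear identities and inequalities pass to the limit. By (4) and (6), we have $\mu$-almost everywhere

$$
\bar K,\bar L\ge0,\qquad\bar S=2\bar K+\bar L+(\bar e-\operatorname{tr}\bar K-\operatorname{tr}\bar L)I,\qquad\bar e\ge\operatorname{tr}\bar K-\tfrac12\bar\sigma. \tag{15}
$$

Test the momentum law in (5) with $\varphi(t/T_k,x/T_k)$. Its right-hand side contributes $O(MT_k^{-2})$. Hence

$$
\int_\Omega\big(\bar p\,\partial_t\varphi+\bar S\nabla_x\varphi\big)\,d\mu=0\qquad\text{for all }\varphi\in C_c^\infty(\Omega). \tag{16}
$$

Let $B_r(z)$ denote space-time balls, and define

$$
\Sigma=\Big\{z\in\Omega:\ \limsup_{r\to0}\mu(B_r(z))/r>0\Big\}.
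$$

**Step 2: $\bar\sigma=0$ at $\mu$-almost every point outside $\Sigma$.** Fix $z=(s_0,x_0)\in\Omega$ and a small $r>0$. Choose $\chi\in C^\infty(\mathbb T^3)$ with $0\le\chi\le1$ and $|\nabla\chi|\le2/r$, equal to one for $|x-x_0|\le r$ and supported in $|x-x_0|\le2r$. Put

$$
\chi_k=\chi(\cdot/T_k),\qquad M_k(s)=\|\chi_ku_k(T_ks)\|^2,\qquad Z=[s_0-r,s_0+r]\times\operatorname{supp}\chi .
$$

The set $Z$ is a compact subset of $B_{3r}(z)$. The mass law in (5) gives

$$
|M_k'(s)|\le\frac Cr\int_{\operatorname{supp}\chi_k}g_k(T_ks,x)\,dx .
$$

Therefore

$$
\sup_{|s-s_0|\le r}M_k(s)\le\int_{s_0-r}^{s_0+r}\Big(\frac{M_k}{2r}+|M_k'|\Big)ds\le\frac Cr[g_k]_k(Z).
$$

For large $k$ we have $|\nabla\chi_k|\le1$. At time $T_ks$, the Gagliardo–Nirenberg inequality then gives

$$
\|\chi_ku_k\|_4^4\le CM_k(s)^{1/2}\|\nabla(\chi_ku_k)\|^3\le CM_k(s)^{1/2}\int_{\operatorname{supp}\chi_k}g_k\,dx .
$$

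Integrating in $s$ and letting $k\to\infty$, we obtain

$$
\int_{B_r(z)}\bar\sigma\,d\mu\le C\Big(\frac{\mu(B_{3r}(z))}r\Big)^{1/2}\mu(B_{3r}(z)). \tag{17}
$$

For $\mu$-almost every $z$, the ratio $\mu(B_{3r}(z))/\mu(B_r(z))$ stays bounded along some sequence $r\to0$. Indeed, at a point of $\operatorname{supp}\mu$ where this fails, $\mu(B_r(z))=O(r^5)$. Such points form a null set, because each set

$$
\{z:\ \mu(B_r(z))\le Nr^5\text{ for all }r<1/N\}
$$

is covered by $O(r^{-4})$ balls of radius $r$ centred in it.

Now divide (17) by $\mu(B_r(z))$ and let $r\to0$ along such a sequence. If $z\notin\Sigma$, the right side tends to zero. The Lebesgue–Besicovitch differentiation theorem proves the claim.

By (15), it follows that $\bar e\ge\operatorname{tr}\bar K$ almost everywhere outside $\Sigma$.

**Step 3: the transverse virial on $\Sigma$.** By (16), Lemma 5 applies locally to the $3\times4$ matrix $(\bar p\,|\,\bar S)$. This matrix therefore has rank at most one at almost every point of $\Sigma$.

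At such a point the symmetric matrix $\bar S$ is a multiple of $\omega\otimes\omega$ for some unit vector $\omega$. Its trace on $\omega^\perp$ vanishes. By (15),

$$
0=\operatorname{tr}\bar S-\omega\cdot\bar S\omega=2\bar e-2\,\omega\cdot\bar K\omega-\operatorname{tr}\bar L-\omega\cdot\bar L\omega .
$$

Thus $\bar e\ge\omega\cdot\bar K\omega$. Together with Step 2, this proves

$$
\bar e\ge\lambda_{\min}(\bar K)\qquad\mu\text{-almost everywhere in }\Omega, \tag{18}
$$

where $\lambda_{\min}$ denotes the least eigenvalue.

**Step 4: contradiction.** Fix $\eta\in C_c((0,1))$ with $0\le\eta\le2$ and $\int\eta=1$, and regard it as a function of time on $\Omega$. Energy conservation gives $\int\eta\,\bar e\,d\mu\le H_0$.

Let $G:\Omega\to\mathcal G$ be Lipschitz and let $\delta>0$. The maps $x\mapsto G(t/T_k,x/T_k)$ have Lipschitz constants $O(1/T_k)$. So for large $k$, Lemma 4 applies to $u_k(t)$ at every time. Averaging in time and using (14), we get $\int\eta\,G:\bar K\,d\mu\ge h-2\delta\Lambda$. Since $\delta$ is arbitrary,

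$$
\int\eta\,G:\bar K\,d\mu\ge h. \tag{19}
$$

Inequality (19) extends to every Borel map $G:\Omega\to\mathcal G$. To see this, approximate $G$ in $L^1(\mu)$ by Lipschitz matrix fields and compose them with the nearest-point projection onto $\mathcal G$.

Now let $G(z)$ be the orthogonal projection onto the lowest eigenspace of $\bar K(z)$, divided by its rank. Then (18) and (19) give

$$
h\le\int\eta\,\lambda_{\min}(\bar K)\,d\mu\le\int\eta\,\bar e\,d\mu\le H_0 .
$$

This contradicts $H_0<h$ and proves Theorem 1. ∎

## 4. A criterion for finite lifespan

The following lemma is a dyadic form of the shrinking-radius argument of [L].

**Lemma 6.** *For each $R>0$, let $V_R\in C^1([0,T))$ and $D_R\in C([0,T))$. Assume $0\le D_R\le D_{R'}\le D$ whenever $R'\le R$, where $D\in C([0,T))$. Suppose that*

$$
|V_R|\le CR(1+D_R),\qquad V_R'\le-\gamma-cD_R+C(R^{-2}+R^{-6}),
$$

*with positive constants $\gamma,c,C$ independent of $R$ and $t$. Then $T<\infty$.*

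*Proof.* Suppose $T=\infty$. Fix $R_0$ with $C(R_0^{-2}+R_0^{-6})\le\gamma/2$. Put $R_k=2^{-k}R_0$ and $F_k(t)=\int_0^tD_{R_k}$. Integrating the hypothesis gives

$$
\tfrac12\gamma t\le CR_0F_0'(t)+C_1,\qquad cF_k(t)\le CR_kF_k'(t)+C_164^k(1+t), \tag{20}
$$

with $C_1$ independent of $k$ and $t$. The first inequality implies $F_0(t)/t\to\infty$.

Let $\kappa=(2C/c)\log64$. Given $t_0$, set $t_{k+1}=t_k+\kappa R_k$, so that $t_k\uparrow t_\infty=t_0+2\kappa R_0$. Choose $t_0$ so large that

$$
cF_k(t_k)\ge2C_164^k(1+t_\infty) \tag{21}
$$

holds for $k=0$.

If (21) holds for some $k$, then (20) and the monotonicity of $F_k$ give $F_k'\ge cF_k/(2CR_k)$ on $[t_k,t_{k+1}]$. Hence

$$
F_{k+1}(t_{k+1})\ge F_k(t_{k+1})\ge64F_k(t_k).
$$

So (21) holds for all $k$. This contradicts $F_k(t_k)\le\int_0^{t_\infty}D<\infty$. ∎

System (1) is invariant under $(u,n,v)(t)\mapsto(\bar u,n,-v)(-t)$. It therefore suffices to treat positive times below.

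## 5. Proof of Theorem 2

Let $d=2$, $H<0$ and $\alpha=M-m$. The sharp inequality [W] now reads $\frac12\|f\|_4^4\le m^{-1}\|f\|^2\|\nabla f\|^2$. With (6), it gives $\alpha>0$ and

$$
\|n+\rho\|^2+\|v\|^2\le\frac{2\alpha}mX,\qquad\Big|\int j\Big|^2\le\alpha X. \tag{22}
$$

For the second bound, apply the sharp inequality to $e^{-i\xi\cdot x}u$ with $\xi=M^{-1}\int j$. This yields $X<\frac12\|u\|_4^4\le m^{-1}\big(MX-|\int j|^2\big)$.

We use the following standard variational fact; see [MR]. If $f\ne0$, $\|f\|^2\le m+\alpha$ and $\|\nabla f\|^2\le\frac12\|f\|_4^4$, then for some $\lambda>0$, $y\in\mathbb R^2$ and $\theta\in\mathbb R$,

$$
\|\lambda^{-1}f(y+\cdot/\lambda)-e^{i\theta}Q\|_{H^1}=o(1)\quad\text{as }\alpha\to0, \tag{23}
$$

uniformly in $f$.

### 5.1. A centre that follows the wave momentum

**Lemma 7.** *Let $\varepsilon>0$. If $\alpha$ is small enough, there are $C^1$ functions $\lambda(t)>0$ and $y(t)$ on the lifespan such that*

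$$
\inf_\theta\|\lambda^{-1}u(t,y+\cdot/\lambda)-e^{i\theta}Q\|_{H^1}\le\varepsilon, \tag{24}
$$

$$
\lambda|\dot y|+|\dot\lambda|/\lambda\le C_\varepsilon\|v\|,\qquad\dot y\cdot\int nv\ge-\varepsilon\|v\|^2. \tag{25}
$$

*Proof.* Let $\varepsilon'>0$ be small. Choose a real radial Schwartz function $\psi$ with $\|\Delta\psi-Q^2\|\le\varepsilon'$. This is possible by cutting off the Fourier transform of $Q^2$ near zero. Put $\Phi_0=Q^2$ and $\Phi_i=\partial_i\psi$ for $i=1,2$.

Write $(\tilde n,\tilde v)=\lambda^{-2}(n,v)(t,y+\cdot/\lambda)$, and impose

$$
\int(\tilde n+Q^2)\Phi_i=0,\qquad i=0,1,2. \tag{26}
$$

Note that $\int\tilde n\Phi_i=\int n(t,x)\Phi_i(\lambda(x-y))\,dx$. This is $C^1$ in $(t,\lambda,y)$, because $n_t=-\operatorname{div}v$. At $n=-Q^2$, $\lambda=1$, $y=0$, its Jacobian in $(\lambda,y)$ is

$$
\operatorname{diag}\big(\|Q\|_4^4,\ell,\ell\big),\qquad\ell=\tfrac12\int Q^2\Delta\psi\ge\tfrac14\|Q\|_4^4 .
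$$

By (22) and (23), at each time there are parameters for which $\|\tilde n+Q^2\|=o(1)$. The implicit function theorem gives a unique nearby solution of (26). It satisfies (24) and $\|\tilde n+Q^2\|=o(1)$. Any two pairs of parameters with the latter property satisfy $|\lambda/\lambda'-1|+\lambda|y-y'|=o(1)$. So the local choices agree and define $C^1$ functions on the whole lifespan.

Differentiating (26) gives

$$
\int\tilde v\cdot\nabla\Phi_i+\frac{\dot\lambda}{\lambda^2}\int\tilde n\,x\cdot\nabla\Phi_i-\dot y\cdot\int\tilde n\nabla\Phi_i=0 .
$$

This is a linear system for $(\dot\lambda/\lambda^2,\dot y)$ whose matrix differs by $o(1)$ from the Jacobian above. Since $\|\tilde v\|=\|v\|/\lambda$, the first bound in (25) follows.

As $\tilde v$ is curl-free, $\int\tilde v\cdot\nabla\partial_i\psi=\int\tilde v_i\Delta\psi$. Hence

$$
\ell\dot y=-\int\tilde v\,\Delta\psi+o(1)\|\tilde v\|=\int\tilde n\tilde v+O(\varepsilon'+o(1))\|\tilde v\| .
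$$

Take the scalar product with $\int nv=\lambda^2\int\tilde n\tilde v$. The main term is nonnegative, so $\dot y\cdot\int nv\ge-C(\varepsilon'+o(1))\|v\|^2$ with $C$ absolute. Choose $\varepsilon'$ small, and then $\alpha$ small. ∎

### 5.2. The moving virial

We centre the multiplier of [L] at $y(t)$. With $r=|x-y(t)|$, set

$$
\vartheta=(1+r^2/R^2)^{-1/2},\qquad a=\vartheta\,(x-y),\qquad w=1-\vartheta^2=|a|^2/R^2,
$$

$$
V_R=\int a\cdot p,\qquad D_R=\int w\big(|\nabla u|^2+n^2\big)+\|v\|^2 .
$$

Then $|V_R|\le R(M+D_R)$. Moreover $D_R$ is nonincreasing in $R$ and at most $X+\|n\|^2+\|v\|^2$.

The symmetric matrix $B=I-\nabla a$ has eigenvalues $1-\vartheta\in[w/2,w]$ and $1-\vartheta^3\in[w,3w/2]$. Using (4) and $n\rho+\frac12n^2\ge\frac14n^2-\rho^2$, we find

$$
B:S\ge w|\nabla u|^2+\tfrac14wn^2-\tfrac12|v|^2-3w|u|^4 .
$$

Since $|\Delta\operatorname{div}a|\le CR^{-2}$, (5) and (7) give

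$$
V_R'\le2H-\tfrac14D_R+3\int w|u|^4+CR^{-2}+\mathcal T,\qquad\mathcal T=-\dot y\cdot P+\dot y\cdot\int Bp. \tag{27}
$$

**The quartic term.** Choose $A=A(\varepsilon)$ with $\|Q\|_{L^2(|x|>A)}\le\varepsilon$. By (24), $\|u\|_{L^2(r>A/\lambda)}\le2\varepsilon$ and $\|u\|_4^4\le C\lambda^2$.

Let $\zeta$ be a cutoff that vanishes for $r\le A/\lambda$, equals one for $r\ge2A/\lambda$, and satisfies $|\nabla\zeta|\le C/r$. Since $\sqrt w\le r/R$ and $|\nabla\sqrt w|\le1/R$, we have $|\nabla(\zeta\sqrt w)|\le C/R$. The Sobolev inequality $\|f\|\le C\|\nabla f\|_1$ gives

$$
\int w|u|^4\le\frac{4A^2}{\lambda^2R^2}\|u\|_4^4+\big\|\zeta\sqrt w\,|u|^2\big\|^2\le C\varepsilon^2D_R+C_\varepsilon R^{-2}, \tag{28}
$$

where $C$ is absolute. Fix $\varepsilon$ so small that $3C\varepsilon^2+\varepsilon\le\frac1{16}$ and that (24) implies $X\simeq\lambda^2$. All constants $C$ below are absolute.

**Proof of (a).** By (22) and (25), $|\dot y|\le C\|v\|/\lambda\le C\sqrt\alpha$. We also have

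$$
\Big|\int j\Big|\le C\sqrt\alpha\,\lambda,\qquad\Big|\int Bp\Big|\le C\big(\sqrt{D_R}+D_R\big).
$$

Write $P=\int nv+\int j$ and use the one-sided bound in (25). This gives

$$
\mathcal T\le(\varepsilon+C\sqrt\alpha)D_R+C\sqrt{\alpha D_R}.
$$

For $\alpha_*$ small, (27), (28) and Young's inequality yield an absolute constant $C_*$ such that

$$
V_R'\le2H+C_*\alpha-\tfrac18D_R+CR^{-2}.
$$

If $H<-C_*\alpha$, we conclude that

$$
V_R'\le H-\tfrac18D_R+CR^{-2}\qquad\text{for all }R>0. \tag{29}
$$

Lemma 6 gives $T_+<\infty$.

**Proof of (b).** We can instead estimate

$$
\mathcal T\le C\lambda^{-1}\big(|P|\sqrt{D_R}+D_R\big)+C\sqrt\alpha\,D_R .
$$

Since $P$ is conserved, there is $\lambda_1>\lambda(0)$ such that (29) holds whenever $\lambda(t)\ge\lambda_1$.

Suppose $T_+=\infty$. By Lemma 6, the set $\{t>0:\lambda(t)>\lambda_1\}$ contains no half-line. So each of its components is a bounded interval $(t_1,t_2)$, with $\lambda=\lambda_1$ at both endpoints.

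Fix $R$ with $CR^{-2}\le|H|/2$. By (22) and (24), $|V_R(t_1)|$ and $|V_R(t_2)|$ are bounded independently of the component. By (25) and (29),

$$
\int_{t_1}^{t_2}\frac{|\dot\lambda|}\lambda\,dt\le\frac C{\sqrt{|H|}}\int_{t_1}^{t_2}\Big(\frac{|H|}2+\frac{\|v\|^2}8\Big)dt\le\frac C{\sqrt{|H|}}\big(V_R(t_1)-V_R(t_2)\big).
$$

Hence $\lambda$ is bounded on $[0,\infty)$. By (22) and (24), so is the energy norm. ∎

## 6. Proof of Theorem 3

Put $X_*=3m^2/M$ if $d=3$, and $X_*=\|\nabla W\|^2$ if $d=4$. In both cases $dH<(d-2)X_*$.

Moreover, $X(t)>X_*$ throughout the lifespan. For $d=3$ this is (9). For $d=4$, the sharp Sobolev inequality $\|u\|_4^4\le X^2/X_*$ and (6) show that $X=X_*$ would force $H\ge X_*/2$. So there is $\delta>0$ with

$$
dH-(d-2)X\le-\delta X. \tag{30}
$$

Constants below may depend on the solution, but not on $t$ or $R$. Let $r=|x|$ and

$$
D=X+\|n\|^2+\|v\|^2,\qquad\mathcal N=\int_{r>2R}n^2,\qquad\mathcal E=\int_{r>R}|u|^4 .
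$$

The radial Sobolev inequality $r^{d-1}|u|^2\le C\|u\|\|\nabla u\|$ gives

$$
\mathcal E\le CR^{1-d}X^{1/2}. \tag{31}
$$

**The localized virial.** Choose a smooth function $\phi$ with $0\le\phi'\le1$, $\phi(s)=s$ for $s\le1$, and $\phi'(s)=0$ for $s\ge2$. Put $a=R\phi(r/R)\,x/r$ and $B=I-\nabla a$. Then $0\le B\le I$, $B=0$ for $r\le R$, and $\operatorname{tr}B\ge1$ for $r\ge2R$. By (4),

$$
B:S\ge-\tfrac d2|v|^2+(\operatorname{tr}B)\big(\tfrac14n^2-|u|^4\big).
$$

Since $d-1-\frac d2\ge\frac12$, (5), (7) and (30) give

$$
\frac d{dt}\int a\cdot p\le-\delta X-\tfrac12\|v\|^2-\tfrac14\mathcal N+d\,\mathcal E+CR^{-2}. \tag{32}
$$

**The wave correction.** Inequality (32) does not control $n$ near the origin. To gain this control we localize the term by which the virial of [GNW] differs from Merle's.

Let $\beta=\nabla(-\Delta)^{-1}n\in\dot H^1$. Then $\operatorname{div}\beta=-n$ and $\beta_t=v$, and Hardy's inequality gives $\|\beta/r\|\le2\|n\|$. Let $\chi=\chi_1(\cdot/R)$, where $\chi_1\in C_c^\infty(B_3)$, $0\le\chi_1\le1$, and $\chi_1=1$ on $B_2$. Put

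$$
U_R=\int\chi\,\beta\cdot v,\qquad\text{so that}\qquad|U_R|\le CR\|n\|\|v\| .
$$

We have $\chi\beta\in C_tH^1\cap C^1_tL^2$ and $v\in C_tL^2\cap C^1_tH^{-1}$. So $U_R$ is $C^1$, and

$$
U_R'=\int\chi|v|^2-\int n(n+\rho)+\int(n+\rho)\big((1-\chi)n+\beta\cdot\nabla\chi\big).
$$

By the definition of $H$,

$$
-\int n(n+\rho)=X-H-\tfrac12\|n\|^2+\tfrac12\|v\|^2 .
$$

The last integrand in $U_R'$ is supported in $r\ge2R$. By Hardy's inequality, its integral is at most

$$
C\|n\|(\mathcal N+\mathcal E)^{1/2}\le\tfrac14\|n\|^2+C(\mathcal N+\mathcal E).
$$

Since $X>X_*$, we have $|H|\le CX$. Therefore

$$
U_R'\le-\tfrac14\|n\|^2+C\big(X+\|v\|^2+\mathcal N+\mathcal E\big). \tag{33}
$$

**Conclusion.** Set $V_R=\int a\cdot p+\kappa U_R$, with $\kappa>0$ small and independent of $R$. Then $|V_R|\le CR(1+D)$. By (32) and (33), there is $c>0$ with

$$
V_R'\le-3cD+C\mathcal E+CR^{-2}.
$$

Using (31), Young's inequality and $D\ge X_*$, we obtain

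$$
V_R'\le-cX_*-cD+C\big(R^{-2}+R^{-2(d-1)}\big).
$$

For $d=3,4$ we have $R^{-2(d-1)}\le R^{-2}+R^{-6}$. Lemma 6, with $D_R=D$, gives $T_+<\infty$. ∎
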